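\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{theorem*}{Theorem}

\title{Automorphism groups of conformal nets are Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\A$ be a conformal net, with no assumption of rationality, strong additivity or finite generation. We prove that $\Aut(\A)$ is a compact Lie group. In particular, no infinite profinite group acts continuously and faithfully on $\A$. The main step is a finiteness theorem for the ground states of $\A$ on the real line: the expectation values of fields form an integral domain, whose fraction field is finitely generated and has transcendence degree at most the central charge.
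\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A conformal net $\A$ encodes a unitary chiral conformal field theory as a family of von Neumann algebras $\A(I)$, indexed by the intervals of $S^1$, acting on a vacuum Hilbert space $H_0$ and covariant under $\mathrm{Diff}^+(S^1)$. Its symmetries are the unitaries of $H_0$ that fix the vacuum $\Omega$ and normalize every $\A(I)$. They form a compact group $\Aut(\A)$. This paper is about which compact groups can occur.

\textbf{Fixed-points conformal nets and their gauge groups.} A closed subgroup $G\subset\Aut(\A)$ gives a new net $\A^G$. For finite $G$, the representations of $\A^G$ are described by the $G$-twisted representations of $\A$. This is due to M\"uger for rational nets \cite{Mug05} and to Mar\'in-Salvador in general.

\begin{theorem*}(\cite{MS26})
If a finite group $G$ acts faithfully on a conformal net $\A$, then $\Rep(\A^G)\cong(\Rep^G(\A))^G$ as balanced $\mathrm W^*$-tensor categories.
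\end{theorem*}

One would like to know how much of the theory of orbifolds this leaves out. A priori, $\Aut(\A)$ could contain the $p$-adic integers, a solenoid or an infinite product of finite groups, and a net could sit at the bottom of an infinite tower of finite Galois extensions. For nets that are only M\"obius covariant this does happen. The tensor product of the nets generated by all the derivatives of the $U(1)$-current carries an action of $\prod_{n\ge1}\mathbb Z/2$, although its $L_0$-eigenspaces are finite-dimensional; compare \cite{DP02}. Our main result, Theorem \ref{thm:main}, says that diffeomorphism covariance rules this out.

\begin{theorem*}
The automorphism group of every conformal net is a compact Lie group.
\end{theorem*}

Thus the theorem of \cite{MS26} already covers all orbifolds by totally disconnected compact groups. Every compact orbifold is a finite orbifold of an orbifold by a connected Lie group.

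\textbf{Earlier results.} By work of Henriques and Tener \cite{HT25,HT26a,HT26b}, $\A$ is generated by a unitary vertex operator algebra $V$. The theorem is known when $V$ is finitely generated \cite{DG02,CKLW18}, which includes the case of rational $V$ \cite{DRXZ26}. To our knowledge it is open whether $V$ is always finitely generated, and we do not prove that it is. We prove a birational form of finite generation, which is enough to control symmetries.

\textbf{Ground states.} Remove a point from the circle. A non-rational net can have translation invariant states of positive energy on the resulting line other than the vacuum; see \cite{BSM90,Tan18} for examples. We regard the pure ones as characters of Zhu's algebra $V/C_2(V)$ (Definition \ref{def:ground}). Let $\X$ be the set of these ground states, and let $S$ be the algebra of functions $x\mapsto x(a)$ on $\X$, for $a\in V$. The following is Theorem \ref{thm:field}.

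\begin{theorem*}
Let $\A$ be a conformal net of central charge $c$. Then $S$ is an integral domain, and its fraction field is a finitely generated extension of $\C$ of transcendence degree at most $c$. Any two ground states lie on a rational curve in $\operatorname{Spec}S$.
\end{theorem*}

The main theorem is proved by induction on $c$. In Section \ref{sec:ground} we obtain ground states as classical limits of vectors of large energy. In Section \ref{sec:net} we use modular theory to attach to a non-vacuum ground state $x$ a conformal net of central charge at most $c-1$, on which the stabilizer of $x$ acts faithfully. The stabilizer is then a Lie group by induction. It remains to exclude that the orbit of $x$ is something like a Cantor set. This is done in Section \ref{sec:variety}. Fusing coherent states produces rational curves of bounded degree between any two ground states. These curves bound the order to which an element of $S$ can vanish at one point. At a generic ground state, each tangent direction of finite order gives a free field, so there are at most $c$ of them. Together the two facts bound the growth of $S$.

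Several ideas are borrowed. The use of modular theory follows the dual nets of \cite{GLW98} and the point fields of \cite{FH81}. The deduction of strong commutativity from local energy bounds follows \cite{CTW22,SL26}. Limit functionals are built from the high weight part of $V/C_2(V)$ in \cite{DRXZ26}. The bound on growth imitates the proof of boundedness of Fano varieties in \cite{Nad91,KMM92}, and differentiation at a very general point comes from \cite{EKL95}.

\section{Preliminaries}

\subsection{Conformal nets and their vertex operator algebras}

We use the definition of conformal net in \cite{MS26} and the conventions of \cite{CKLW18} for unitary vertex operator algebras. Fix a conformal net $\A$ of central charge $c$. The letter $C$ denotes constants that may change from line to line.

\begin{theorem}(\cite{HT25}, \cite[Thms.~A, B and App.~A]{HT26a}, \cite[Thm.~5.11]{HT26b})\label{thm:HT}
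\begin{enumerate}
\item The eigenspaces $V_n$ of $L_0$ are finite-dimensional. Their sum $V$ is a simple unitary vertex operator algebra which is strongly local, in particular energy-bounded, and which generates $\A$.
\item For every $u\in V$, the map $v\mapsto Y(3^{-L_0}v,2/3)u$ is bounded.
\item The bilinear map $(u,v)\mapsto Y(4^{-L_0}v,-2/3)4^{-L_0}u$ is bounded.
\end{enumerate}
\end{theorem}

By \cite[Thm.~6.9]{CKLW18}, $\Aut(\A)$ is the group of unitary automorphisms of $V$. It is closed in $\prod_nU(V_n)$, hence compact. We write $Y(a,w)=\sum a_{(n)}w^{-n-1}$, $\omega$ for the conformal vector, $B$ for the invariant bilinear form, and $a^\dagger=(-1)^{L_0}\theta a$, where $\theta$ is the PCT operator.

Let $C_2(V)$ be the span of the vectors $a_{(-2)}b$. The quotient $R=V/C_2(V)$ is a graded commutative algebra under $a_{(-1)}b$, with involution $\dagger$ \cite{Zhu96}. We say that $V$ is \emph{$C_2$-cofinite} if $\dim R<\infty$.

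\begin{lemma}\label{lem:base}
If $c<1$, then $V$ is $C_2$-cofinite. If $V$ is $C_2$-cofinite, then $\Aut(\A)$ is a Lie group and
\begin{equation}\label{eq:cardy}
\limsup_{\beta\to0^+}\ \beta\log\operatorname{Tr}_Ve^{-\beta L_0}\le\pi^2c/6 .
\end{equation}
\end{lemma}
\begin{proof}
For $c<1$, $V$ is a finite sum of irreducible modules of a minimal Virasoro algebra, and these are $C_2$-cofinite \cite{ABD04}. Suppose that $V$ is $C_2$-cofinite. Then $V$ is generated by some $V_{\le n}$ \cite{Li99}, so $\Aut(\A)$ embeds in $U(V_{\le n})$. By \cite[Thm.~1 and Prop.~3]{DRXZ26}, $V$ is rational and its irreducible modules have non-negative conformal weights. So \eqref{eq:cardy} follows from the modular invariance of characters \cite{Zhu96}.
\end{proof}

\subsection{Fields on the real line}\label{sec:fields}

Let $P\ge0$ be a self-adjoint operator on a Hilbert space $H$. Write $H^\infty=C^\infty(P)$, and $\Pi_E$ for the spectral projection of $[0,E]$. A \emph{field} on $(H,P)$ is a sesquilinear form $\Phi$ on $H^\infty$ such that $(1+P)^{-k}\Phi(1+P)^{-k}$ is bounded for some $k$. It is the same to give compatible operators $\Pi_E\Phi\Pi_E$ whose norms grow polynomially. We put $\Phi(t)=e^{itP}\Phi e^{-itP}$. For a Schwartz function $f$, the form $\Phi(f)=\int f(t)\Phi(t)dt$ is an operator on $H^\infty$, jointly continuous in $f$ and the vector \cite{FH81}.

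We use the following form of the \emph{commutator theorem} \cite{Fro77}. Suppose that a Hermitian form $A$ and all its iterated commutators with $P$ are bounded by multiples of $1+P$. Then $A$ is a continuous operator on $H^\infty$ and is essentially self-adjoint there. Moreover $e^{isA}$ acts smoothly on $H^\infty$, with at most exponential growth in each norm $\|(1+P)^k\cdot\|$.

Identify $S^1\setminus\{-1\}$ with $\R$ by $z=(1+w)/(1-w)$, $w=it$, and let $P$ be the generator of translations on $H_0$. For quasi-primary $a\in V_h$ put $\phi(a,t)=(dz/dw)^hY(a,z)$, and extend to $V$ by $\phi(L_{-1}a,t)=-i\partial_t\phi(a,t)$. Then $\phi(a,t)^*=\phi(a^\dagger,t)$, and these fields have the operator product expansions of $V$ in the variable $w$. We write $T(f)=\frac1{2\pi}\phi(\omega,f)$, so that $P=T(1)$.

After a rotation, the map $z\mapsto z/3+2/3$ becomes $t\mapsto3t+2i$. So Theorem \ref{thm:HT}(2) says that $e^{-P}\phi(a,0)e^{-P}$ is bounded for all $a$. By dilation covariance $\|\Pi_E\phi(a,0)\Pi_E\|\le CE^{\wt a}$, and $\phi(a,0)$ is a field on $(H_0,P)$.

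\subsection{Local energy bounds}

Let $\mathcal P$ be the tensor $*$-algebra on the symbols $\phi(a,f)$, for $a\in V$ and $f\in C_c^\infty(\R)$. It acts on $C^\infty(L_0)$. For every $0\le g\in C^\infty_c(\R)$, the operator $T(g)$ is bounded below \cite{FH05}.

\begin{lemma}\label{lem:local}
Let $X\in\mathcal P$ have test functions supported in a compact interval $K$. Let $q\in C_c^\infty(\R)$ satisfy $0\le q\le1$ and $q=1$ near $K$. Then there are $k$ and $C$ such that
\[
\|X\xi\|\le C\la\xi,(1+T(q^2)^{2k})\xi\ra^{1/2},\qquad\xi\in C^\infty(L_0).
\]
For a product of given fields, one can take $k$ fixed and $C$ a product of continuous seminorms of the test functions.
\end{lemma}
\begin{proof}
By Section \ref{sec:fields}, $\|X\xi\|\le C\|(1+P)^k\xi\|$ with $k$ and $C$ of this kind. Choose $0\le b\in C_c^\infty(\R)$ of integral $1$, supported away from $q$. For $0<\epsilon<1$ put
\[
g_\epsilon=q^2+\epsilon\,\frac{1-q^2}{1+\ell_\epsilon b},
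\]
where $\ell_\epsilon$ is determined by $\int(1/g_\epsilon-1/\epsilon)=0$. Then $0\le\ell_\epsilon\le|\operatorname{supp}q|$. Let $\psi$ be the diffeomorphism of $\R$ with $\psi'=1/g_\epsilon$ which is the identity near $K$. It is given by one affine map near both $\pm\infty$, so it is smooth on $S^1$. Its implementer commutes with $X$ and conjugates $P$ into $T(g_\epsilon)+\kappa_\epsilon$, where $\kappa_\epsilon$ is a fixed multiple of $\int((\sqrt{g_\epsilon})')^2$ \cite{FH05}. Hence
\[
\|X\xi\|\le C\|(1+\kappa_\epsilon+T(g_\epsilon))^k\xi\|.
\]
We have $|(\sqrt{g_\epsilon})'|\le|q'|$ on $\operatorname{supp}q$, so $\kappa_\epsilon$ stays bounded as $\epsilon\to0$. Also $g_\epsilon\to q^2$ as smooth vector fields on $S^1$. The claim follows in the limit.
\end{proof}

\section{Ground states of conformal nets}\label{sec:ground}

\subsection{Ground states}

Let $[a_1(w_1)\cdots a_n(w_n)]$ denote the image in $R$ of $Y(a_1,w_1)\cdots Y(a_n,w_n)\Omega$. The commutator formula gives
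\begin{equation}\label{eq:rec}
\begin{split}
[a_1(w_1)\cdots a_n(w_n)]={}&[a_1]\,[a_2(w_2)\cdots a_n(w_n)]\\
&+\sum_{j\ge2,\ m\ge0}\frac{[a_2(w_2)\cdots(a_{1(m)}a_j)(w_j)\cdots a_n(w_n)]}{(w_1-w_j)^{m+1}} .
\end{split}
\end{equation}
So this expression is an $R$-valued polynomial in the $(w_j-w_l)^{-1}$. It is symmetric by locality, and it factors as a product when one group of variables is translated to infinity. Given a linear functional $x$ on $R$, we apply $x$ and substitute $i(t_j-t_l-i0)$ for $w_j-w_l$, $j<l$. This defines a translation invariant functional $W_x$ on $\mathcal P$.

\begin{definition}\label{def:ground}
A functional $x$ on $R$ is \emph{admissible} if $W_x$ is a pointwise limit of states $\la\xi,\cdot\,\xi\ra$ given by unit vectors $\xi\in C^\infty(L_0)$. A \emph{ground state} is an admissible character of $R$. We write $\X$ for the set of ground states, and $\X_1=\{x\in\X\mid x(\omega)\le1\}$.
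\end{definition}

If $x$ is admissible, then $W_x$ is positive. It inherits the commutation relations, the lower bounds on $T(g)$, and Lemma \ref{lem:local}. The connected two-point function of $\omega$ has spectral density $cp^3/12+2x(\omega)p$, so $x(\omega)\ge0$. Applying Lemma \ref{lem:local} to $\phi(a,f)$ with $\int f=1$, we find polynomials $p_a$ such that
\begin{equation}\label{eq:dom}
|x(a)|^2\le x(p_a(\omega))\quad\text{for all admissible }x.
\end{equation}
Hence $\X_1$ is compact for pointwise convergence. The set $\X$ is stable under $\Aut(\A)$ and under the dilations $x\mapsto x\circ\mu^{L_0}$, $\mu>0$.

\begin{lemma}\label{lem:pure}
Let $x$ be admissible, with $x(\omega^{2k})\le E^{2k}$ for all $k$. Then $x$ is the integral of a probability measure on the compact set $\{y\in\X\mid y(\omega)\le E\}$.
\end{lemma}
\begin{proof}
Take $f$ supported in $[1,2]$ with $\int f=1$, and put $f_L(t)=f(t/L)/L$. For $s\in V$ put $x_s=x(s^\dagger s\,\cdot\,)$. By \eqref{eq:rec},
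\[
W_x\big(\phi(s,f_L)^*X\phi(s,f_L)\big)\longrightarrow W_{x_s}(X)\qquad(L\to\infty).
\]
So $x$ is positive on $R$, and each non-zero $x_s$ is a multiple of an admissible functional. In the GNS representation of the commutative algebra $R$, the hypothesis and the Cauchy--Schwarz inequality give $\|\omega\|\le E$. Then \eqref{eq:dom}, applied to the $x_s$, shows that every element of $R$ is bounded. Thus $x$ is the integral of a measure on characters. By the Stone--Weierstrass theorem, every character in its support is a limit of normalized functionals $x_s$, and so is admissible.
\end{proof}

\subsection{Classical limits}

Put $Z=\{\pm i,\pm2i\}$. We call $\xi\in C^\infty(L_0)$ \emph{tame} if, for all $a_j\in V_{h_j}$, the distribution $\la\xi,\phi(a_1,t_1)\cdots\phi(a_n,t_n)\xi\ra$ is the boundary value of a rational function of the following kind. It is bounded as any $t_j\to\infty$, and its only poles are along $t_j=t_l$, of order at most $h_j+h_l$, and along $t_j\in Z$, of order at most $2h_j$. For given weights, these functions form a finite-dimensional space.

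Let $\mathcal H\subset V$ be the annihilator of $C_2(V)$ under $B$. It is stable under $\dagger$, and $\mathcal H_N\cong R_N^*$. By invariance of $B$, its elements are quasi-primary and are killed by $a_{(n)}$ for all $n\ge2\wt a$. For homogeneous $u,v\in\mathcal H$, put
\[
\xi(u,v)=\phi(u,i)\phi(v,2i)\Omega=2^{-\wt u}(2/9)^{\wt v}\,Y(v,-1/3)u .
\]
By Theorem \ref{thm:HT}(3),
\begin{equation}\label{eq:pants}
\|2^{L_0}\xi(u,v)\|\le C^{1+\wt u+\wt v}\|u\|\|v\| .
\end{equation}
Matrix coefficients between these vectors are vacuum correlation functions with elements of $\mathcal H$ inserted at the points of $Z$. So every vector in their closed span in $C^\infty(L_0)$ is tame.

A \emph{curve of ground states} is an algebra homomorphism $\gamma:R\to\C(t)$ with two properties. For $a\in V_h$, the function $\gamma(a)$ is bounded at infinity and has poles only in $Z$, of order at most $2h$. For real $t$, the character $\gamma_t=\gamma(\cdot)(t)$ lies in $\X$.

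\begin{proposition}\label{prop:limit}
Let $\xi_\Lambda$ be tame unit vectors, indexed by a sequence $\Lambda\to+\infty$, such that $\limsup\|(L_0/\Lambda^2)^k\xi_\Lambda\|\le E^k$ for all $k$. Put
\[
\Gamma_\Lambda(a_1,t_1;\dots;a_n,t_n)=\Lambda^{-\sum\wt a_j}\la\xi_\Lambda,\phi(a_1,t_1)\cdots\phi(a_n,t_n)\xi_\Lambda\ra .
\]
Along a subsequence, all these functions converge to $\int\prod_j\gamma(a_j)(t_j)\,d\mu(\gamma)$, for a probability measure $\mu$ on curves of ground states. The curves in its support satisfy $\gamma_t(\omega)\le C_0E$, where $C_0$ is independent of the vectors.
\end{proposition}
\begin{proof}
\emph{Rescaling.} Translate $\xi_\Lambda$ by $-t$ and dilate it by $\Lambda$. The resulting vector $\xi_{\Lambda,t}$ has correlation functions $\Gamma_\Lambda(a_1,t+s_1/\Lambda;\dots;a_n,t+s_n/\Lambda)$. Multiply such a function by
\[
\prod_{j<l}(s_j-s_l)^{h_j+h_l}\prod_j\prod_{\zeta\in Z}(t+s_j/\Lambda-\zeta)^{2h_j}.
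\]
The product is a polynomial in $s$ of bounded degree. By the operator product expansion, it is the same factor times $\Gamma_\Lambda(Y(a_1,is_1)\cdots Y(a_n,is_n)\Omega,t)$. So if the one-point functions $\Gamma_\Lambda(b,\cdot)$ are bounded, or converge, for all $b$ in a vertex subalgebra, then so do the smeared correlation functions of that subalgebra in $\xi_{\Lambda,t}$. This holds locally uniformly in $t$.

\emph{Boundedness.} By tameness, the $n$-point function of $\omega$ is a fixed linear function of finitely many numbers $\la\xi_\Lambda,L_{m_1}\cdots L_{m_n}\xi_\Lambda\ra$. These are $O(\Lambda^{2n})$ by the linear energy bounds for the $L_m$. The Virasoro subalgebra is spanned by the vectors $b=L_{-m_1}\cdots L_{-m_n}\Omega$ with $m_j\ge2$, which have weight at least $2n$. So $\Gamma_\Lambda(b,\cdot)$ is bounded for these $b$. By rescaling and Lemma \ref{lem:local}, $\|X\xi_{\Lambda,t}\|$ is bounded for every $X\in\mathcal P$.

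Now let $(t_1,\dots,t_n)$ range over a closed ball that avoids the diagonals. Let $A_j$ be $\Lambda^{-h_j}\phi(a_j,\cdot)$ averaged against a mollifier of width $1/\Lambda$ at $t_j$. For large $\Lambda$, the $A_j$ generate commuting $*$-algebras. Repeated use of Cauchy--Schwarz bounds $\|A_1\cdots A_n\xi_\Lambda\|$ in terms of norms $\|(A_j^*A_j)^k\xi_\Lambda\|$, which are bounded by the previous paragraph. On a fixed finite-dimensional space of functions, mollification converges uniformly to the identity. Hence every $\Gamma_\Lambda$ is bounded, and we pass to a subsequence along which all of them converge. Call the limit $\Gamma$.

\emph{The limit.} The coefficient of $(i(t_1-t_2))^{-m-1}$ in $\Gamma_\Lambda(a,t_1;b,t_2;\dots)$ is
\[
\Lambda^{-m-1}\Gamma_\Lambda(a_{(m)}b,t_2;\dots).
\]
Taking $m\ge0$ shows that $\Gamma$ has no poles on the diagonals. Taking $m=-2$ shows that it vanishes on $C_2(V)$. Taking $m=-1$ shows that restriction to a diagonal is given by the product of $R$. So $\Gamma$ is a positive functional on the commutative $*$-algebra generated by symbols $(a,t)$, with $a\in R$ and $t\in\R$. By rescaling, each $\Gamma(\cdot,t)$ is admissible.

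On the finite-dimensional space of possible one-point functions of $\omega$, evaluation at a real point is a combination of finitely many Fourier coefficients, with uniformly bounded coefficients. Using this in each variable gives $|\Gamma(\omega^k,t)|\le(C_0E)^k$. By Lemma \ref{lem:pure}, each symbol $(a,t)$ is bounded in the GNS representation of $\Gamma$. So $\Gamma$ is the integral of a measure $\mu$ on characters. A character in the support of $\mu$ satisfies every relation that holds in this representation, and its value at time $t$ lies in the support of the measure of Lemma \ref{lem:pure}. It is therefore a curve of ground states with the stated bound.
\end{proof}

\begin{corollary}\label{cor:exist}
If $V$ is not $C_2$-cofinite, there is a ground state with $x(\omega)>0$.
\end{corollary}
\begin{proof}
Apply Proposition \ref{prop:limit} to unit vectors of $\mathcal H_N$, with $\Lambda^2=N\to\infty$. The zeroth Fourier coefficient of $\Gamma_\Lambda(\omega,\cdot)$ is $1$. So $\gamma(\omega)\ne0$ for some curve $\gamma$.
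\end{proof}

\section{The conformal net of a ground state}\label{sec:net}

In this section we assume $c\ge1$. We fix $x\in\X$ and write $x(\omega)=\lambda^2/2$ with $\lambda\ge0$. Let $H_x$ be the GNS space of $W_x$, with cyclic vector $\Omega$ and domain $D=\mathcal P\Omega$. By \eqref{eq:rec}, the matrix coefficients of translations on $D$ extend to bounded holomorphic functions on the upper half-plane. Since $x$ is a character, they factor at infinity. So the generator $P$ of translations is positive, with kernel $\C\Omega$. The domain $D$ is translation invariant, hence dense in $H_x^\infty$.

\subsection{Energy bounds and locality}

\begin{lemma}\label{lem:Pbound}
For real $g\in C_c^\infty(\R)$ we have $\pm T(g)\le C(1+P)$ on $D$. Every $\phi(a,0)$ is a field on $(H_x,P)$.
\end{lemma}
\begin{proof}
Let $H_T\subset H_x$ be the subspace generated from $\Omega$ by the $T(g)$. The correlation functions of $\omega$ depend only on $c$ and $\lambda$. They are therefore the vacuum correlation functions of
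\[
\tfrac12{:}j^2{:}+Qj'+\lambda j+\lambda^2/2,\qquad c=1+12Q^2,
\]
where $j$ is the $U(1)$-current and $Q$ is real \cite{BSM90}. The usual Fock space estimates give the first claim on $H_T$. By the commutator theorem, $e^{isT(f)}$ is defined on $H_T$ and acts smoothly on $H_T^\infty$. By Lemma \ref{lem:local}, every $X\in\mathcal P$ extends to a continuous map $H_T^\infty\to H_x$. So $\mathcal P$ and $P$ act on $D'=\mathcal PH_T^\infty$, with the same relations as on $D$.

For real $f$, the derivation $i[T(f),\cdot]$ acts on a smeared field by a Lie derivative of the test function, plus fields of lower weight. It therefore integrates to a flow $\alpha_s$. Given $\xi=X\Omega$, the vectors $\xi_s=\alpha_s(X)e^{isT(f)}\Omega\in D'$ solve $\dot\xi_s=iT(f)\xi_s$. Let $Y_s=P+T(k_s)+\kappa_s$ solve $\dot Y_s=i[T(f),Y_s]$ with $Y_1=P$. Here $1+k_s$ is the constant vector field transported by the flow of $f$, and $\kappa_s\in\R$. Then $\la\xi_s,Y_s\xi_s\ra$ is constant, so
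\[
\la\xi,(P+T(k_0)+\kappa_0)\xi\ra\ge0 .
\]
Take for $\pm f$ a function that increases from $0$ to $1$ on $[0,1]$, equals $1$ on $[1,L]$, and decreases to $0$ on $[L,L+1]$, with fixed shapes at the two ends. For the right sign and large $L$, we have $k_0=-g_1+g_2(\cdot-L)$ with $0\ne g_1\ge0$, and $g_1,g_2,\kappa_0$ do not depend on $L$. As $L\to\infty$, the expectation of $T(g_2(\cdot-L))$ tends to a fixed multiple of $\|\xi\|^2$. Hence $T(g_1)\le P+C$ on $D$.

Any real $g\in C_c^\infty(\R)$ is dominated by a positive combination of translates of $g_1$, and $T$ of the difference is bounded below. This proves the first claim. By the commutator theorem and Lemma \ref{lem:local}, $\|\phi(a,f)(1+P)^{-k}\|$ is bounded by a seminorm of $f$, for $f$ supported in a fixed interval. Translation invariance extends this to a Schwartz seminorm. Choosing $\hat f=1$ on $[-E,E]$ gives a polynomial bound on $\Pi_E\phi(a,0)\Pi_E$.
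\end{proof}

Let $M$ be the von Neumann algebra generated by the closures of the $\phi(a,f)$ with $\operatorname{supp}f\subset(0,\infty)$.

\begin{lemma}\label{lem:strong}
If $\operatorname{supp}f\subset(-\infty,0)$, the closure of $\phi(a,f)$ is affiliated with $M'$. The vector $\Omega$ is cyclic and separating for $M$.
\end{lemma}
\begin{proof}
Put $X=\phi(a,f)$, and let $X'$ be one of the generators of $M$. Choose $q$ as in Lemma \ref{lem:local}, supported in $(-\infty,0)$, and put $\rho_\epsilon=e^{-\epsilon T(q^2)^2}$. This is a Gaussian average of the $e^{isT(q^2)}$. So it preserves $H_x^\infty$, commutes there with $X'$, and tends there to the identity as $\epsilon\to0$. By Lemma \ref{lem:local}, $\overline X\rho_\epsilon$ is bounded. It and its adjoint preserve $H_x^\infty$ and commute with every $X'$, so $\overline X\rho_\epsilon\in M'$. For $m\in M$ and $\xi\in H_x^\infty$ we get $\rho_\epsilon m\xi\to m\xi$ and $\overline X\rho_\epsilon m\xi=mX\rho_\epsilon\xi\to mX\xi$. Hence $\overline X$ commutes with $m$. Positivity of $P$ and the Reeh--Schlieder argument show that $\Omega$ is cyclic for both $M$ and $M'$.
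\end{proof}

\subsection{The vertex algebra of local fields}

Let $U$ be the set of fields $\Phi$ on $(H_x,P)$ such that the closure of $\Phi(f)$ is affiliated with $M$ when $\operatorname{supp}f\subset(0,\infty)$, and with $M'$ when $\operatorname{supp}f\subset(-\infty,0)$. The elements of $M'$ and $M$ that are smooth under translations preserve $H_x^\infty$, and they are $*$-strongly dense by one-sided mollification. So it is equivalent to ask that $\Phi(f)$ commute with them on $H_x^\infty$. This shows that $U$ is a vector space, stable under the adjoint $\dagger$, and that a field which is a weak limit of elements of $U$ belongs to $U$. We write $\partial=[P,\cdot]$ and $\la\Phi\ra=\la\Omega,\Phi\Omega\ra$.

\begin{proposition}\label{prop:U}
The space $U$ is a graded vertex algebra $\bigoplus_{n\ge0}U_n$ with $U_0=\C$. The form $(\Phi|\Psi)=\la\Phi^\dagger_{(2n-1)}\Psi\ra$ is positive definite on $U_n$. The map $\iota:a\mapsto\phi(a,0)$ is an injective homomorphism $V\to U$ that commutes with $\dagger$, and $x=\la\iota(\cdot)\ra$.
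\end{proposition}
\begin{proof}
Elements of $U$ commute at distinct points, and their commutators have finite order. So for $\Phi_1,\dots,\Phi_n\in U$ and large even $N$, the form-valued distribution $\prod_{j<l}(t_j-t_l)^N\Phi_1(t_1)\cdots\Phi_n(t_n)$ is independent of the order of the factors. Compress it by $\Pi_E$. Moving $\Phi_j$ to either end and using $P\ge0$, we see that its spectrum in $t_j$ lies in $[-E,E]$. It is therefore smooth, and its Taylor coefficients are bounded polynomially in $E$. They are thus fields. They are limits of products localized near one point, so they lie in $U$. Define $\Phi_{(m)}\Psi$ by
\[
(it)^N\Phi(t)\Psi(0)\sim\sum_m(it)^{N-m-1}\Phi_{(m)}\Psi .
\]
The symmetry for $n=3$ is the locality axiom, and the vacuum and translation axioms are clear. Taking $E=0$ shows that the Wightman functions of $U$ are the rational correlation functions of this vertex algebra. The map $\iota$ is a homomorphism by the definition of $W_x$, and it is injective because $V$ is simple.

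We construct the grading. Since $e^{itP}Me^{-itP}\subset M$ for $t\ge0$, Borchers' theorem \cite{Bor92} writes the modular group of $(M,\Omega)$ as unitaries $D_\mu$, $\mu>0$, with $D_\mu PD_\mu^*=\mu P$. They act on $U$ by conjugation. On $\Omega^\perp$, the real subspace $\overline{M_{\mathrm{sa}}\Omega}$ and the translations form a non-degenerate standard pair. Any such pair is a multiple of the one-particle pair of the $U(1)$-current \cite[Sec.~2]{LW11}. Explicitly, $\Omega^\perp=L^2(\R_+,p\,dp)\otimes_\R\mathcal K$ for a real Hilbert space $\mathcal K$, with $P=p$ and $(D_\mu\psi)(p)=\mu\psi(\mu p)$. For real $g$ and $k\in\mathcal K$, the vector $\hat g\otimes k$ lies in the real subspace when $g$ is supported in $(0,\infty)$, and in its symplectic complement when $g$ is supported in $(-\infty,0)$.

Let $\Phi\in U$ be Hermitian. The component of $\Phi(f)\Omega$ in $\Omega^\perp$ is $\hat f(p)A(p)$, where $(1+p)^{-l}A$ is square integrable for some $l$. For $k\in\mathcal K$, extend $A_k=\la k,A\ra$ by $A_k(-p)=\overline{A_k(p)}$. For real $f$ and $g$ with supports separated by a point,
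\[
0=2i\operatorname{Im}\la\hat g\otimes k,\Phi(f)\Omega\ra=\int_\R\overline{\hat g(p)}\hat f(p)A_k(p)\,p\,dp .
\]
So the Fourier transform of $pA_k(p)$ is supported at $0$, and $pA_k(p)$ is a polynomial. Square integrability kills its constant term and bounds its degree independently of $k$. Hence $A$ is a polynomial. As $\Omega$ is separating, $\Phi$ is determined by $\la\Phi\ra$ and $A$. It follows that $\Phi$ is a finite sum of elements of
\[
U_n=\{\Psi\in U\mid D_\mu\Psi D_\mu^*=\mu^n\Psi\},\qquad n\ge0,
\]
and that $U_0=\C$. This is a vertex algebra grading. For $\Phi\in U_n$ we have $\la\Phi^\dagger(t)\Phi(0)\ra=(\Phi|\Phi)(it+0)^{-2n}$, which proves positivity.
\end{proof}

The map $\iota$ need not preserve the gradings. We write $\mathsf D$ for the grading operator of $U$, and record two facts about a derivation $d$ of $U$.
\begin{itemize}
\item[(a)] If $d\circ\iota=0$ and $\la d(\cdot)\ra=0$, then $d=0$. Indeed, $(d\Phi)(f)\Omega$ is then orthogonal to $D$.
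\item[(b)] If $d$ has degree zero and commutes with $\dagger$, it is skew-Hermitian for $(\cdot|\cdot)$.
\end{itemize}

\subsection{The conformal structure}

\begin{lemma}\label{lem:complete}
The space $U_1$ is complete for $(\cdot|\cdot)$.
\end{lemma}
\begin{proof}
Let $K\in U_1$ be Hermitian of norm one. Skew-symmetry gives $K_{(0)}K=0$, so $K$ has scalar commutators. Decompose $K$ smoothly into dyadic frequency pieces. A piece $A$ that lowers energy by about $p$ has $[A,A^*]\le Cp^2$. Also $A^n\Pi_E=0$ for some $n\le CE/p$, when $p\le E$. The canonical commutation relations then give $\|A\Pi_E\|^2\le CEp$. The low frequency remainder tends weakly to zero, because $K(t)$ does so as $|t|\to\infty$. Summing over $p$ gives $\|\Pi_EK\Pi_E\|\le CE$, with $C$ independent of $K$. So a Cauchy sequence in $U_1$ converges to a field, which lies in $U_1$.
\end{proof}

\begin{theorem}\label{thm:IR}
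The vertex algebra $U$ is a simple unitary vertex operator algebra of central charge at most $c$.
\begin{enumerate}
\item There is an injective graded homomorphism $j:V\to U$, and $\|x|_{V_N}\|\le\lambda^N/\sqrt{N!}$ for all $N$.
\item If $\lambda>0$, then $U$ is the tensor product of the rank one Heisenberg algebra and the vertex operator algebra of a conformal net $\A_x$ of central charge at most $c-1$. The stabilizer of $x$ in $\Aut(\A)$ embeds continuously in $\Aut(\A_x)$.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{The conformal vector.} The two-point function of $\omega$ shows that
\[
\iota(\omega)=\lambda^2/2+\lambda J+\tau,
\]
where $\tau\in U_2$ is Hermitian with $(\tau|\tau)=c/2$, and $J\in U_1$ is Hermitian of norm one. If $\lambda=0$ we put $J=0$. By (a), the derivation $\iota(\omega)_{(0)}-\partial$ vanishes. Separating degrees gives $J_{(0)}=0$ and $\tau_{(0)}=\partial$.

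By Lemma \ref{lem:complete}, we can write $\tau=\nu+\partial K$, with $K\in U_1$ and $\nu$ Hermitian and orthogonal to $\partial U_1$. Then $\nu_{(0)}=\partial$ and $\la\nu_{(2)}(\cdot)\ra=0$. The operator $e=\nu_{(1)}-\mathsf D$ is a derivation as in (b). Skew-symmetry gives $\nu_{(2)}\nu=0$ and $\nu_{(1)}\nu=2\nu$, so $e$ commutes with $\nu_{(2)}$. For $\Phi,\Psi\in U_n\cap\ker\nu_{(2)}$, the commutator formula gives
\[
0=\la\nu_{(2)}Y(\Psi,w)\Phi\ra=(w^2\partial_w+2nw)\la Y(\Psi,w)\Phi\ra+2w\la Y(e\Psi,w)\Phi\ra .
\]
The first term vanishes by homogeneity. Taking $\Phi=(e\Psi)^\dagger$ shows that $e=0$ on $\ker\nu_{(2)}$. If $e=0$ on $U_{n-1}$, then $eU_n\subset\ker\nu_{(2)}$, so $e^2=0$ on $U_n$, and $e=0$ on $U_n$ by (b). Hence $e=0$, and $\nu$ is a conformal vector. Its central charge is $2(\nu|\nu)\le c$.

Since $U_0=\C$ and $\nu_{(2)}U_1=0$, the algebra $U$ is spanned by derivatives of quasi-primary vectors and has an invariant bilinear form. With PCT operator $(-1)^{\mathsf D}\dagger$, the invariant Hermitian form agrees with $(\cdot|\cdot)$ on quasi-primaries. It is therefore positive definite, and $U$ is simple.

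\emph{The net.} The Hilbert completion of $U$ is identified with $H_x$, as both are generated by the same Wightman functions on the line. Powers of $P$ are dominated by powers of $1+\nu_{(1)}$. Using rotations and a partition of unity, we deduce that the vertex operators of $U$ are energy-bounded. The algebras they generate on the two half-circles lie in $M$ and $M'$. By M\"obius covariance they form a local net, exactly as in \cite[Sec.~6]{CKLW18}; that construction does not use the dimensions of the weight spaces. This net contains the Virasoro net of $\nu$ with the same M\"obius representation, so it is diffeomorphism covariant \cite[Prop.~3.7]{Car04}. By Theorem \ref{thm:HT}(1), the $U_n$ are finite-dimensional.

\emph{Part (1).} Since $J_{(0)}=0$, the operator $J_{(1)}$ is a locally nilpotent derivation, and $\sigma=e^{\lambda J_{(1)}}$ is an automorphism commuting with $\dagger$. Put $d=\tau_{(1)}-\mathsf D=-K_{(0)}$. It is a derivation as in (b), and $dJ=J_{(0)}K=0$. Thus
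\[
\iota(\omega)_{(1)}=\mathsf D+d+\lambda J_{(1)}=\sigma(\mathsf D+d)\sigma^{-1}.
\]
Put $j=\sigma^{-1}\iota$. For $a\in V_N$ we get $(\mathsf D+d)j(a)=Nj(a)$. A skew-Hermitian operator has no non-zero real eigenvalue, so $j(a)\in U_N$.

Let $a\in V_N$ be quasi-primary, and let $u$ be the quasi-primary component of $j(a)$ in $U$. The decomposition into derivatives of quasi-primaries is orthogonal for $(\cdot|\cdot)$. So $\|u\|^2\le(j(a)|j(a))=\|a\|^2$, and
\[
|x(a)|=|\la\sigma j(a)\ra|=\frac{\lambda^N}{N!}\,|\la J_{(1)}^Nu\ra|\le\frac{\lambda^N}{\sqrt{N!}}\,\|a\| .
\]
As $x$ kills $L_{-1}V$, this proves (1).

\emph{Part (2).} Since $J_{(0)}=0$, the algebra $U$ is the tensor product of the Heisenberg algebra of $J$ and its commutant $U'$. This commutant is a unitary subalgebra, hence strongly local \cite[Thm.~7.1]{CKLW18}, and has central charge at most $c-1$. Let $\A_x$ be its net. The stabilizer of $x$ acts on $H_x$ by a strongly continuous unitary representation that commutes with $P$ and normalizes $M$. So it acts on $U$ by graded automorphisms that commute with $\dagger$ and make $\iota$ equivariant. They fix $\iota(\omega)$, hence $J$ and $\nu$, and so they restrict to unitary automorphisms of $U'$. An element that is trivial on $U'$ is trivial on $U$, and hence on $V$.
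\end{proof}

\begin{corollary}\label{cor:cardy}
The bound \eqref{eq:cardy} holds for every conformal net, and for $U$.
\end{corollary}
\begin{proof}
Use induction on $\lfloor c\rfloor$. Lemma \ref{lem:base} covers the $C_2$-cofinite case. Otherwise, apply Theorem \ref{thm:IR} to the ground state of Corollary \ref{cor:exist}. The Heisenberg factor contributes $\pi^2/6$, and $U'$ contributes at most $\pi^2(c-1)/6$.
\end{proof}

\section{The variety of ground states}\label{sec:variety}

We keep the assumption $c\ge1$. Let $\mathfrak a\subset V$ be the common kernel of all ground states. It is graded, and $S=V/\mathfrak a$ is a graded quotient algebra of $R$. Every curve of ground states factors through $S$.

For $x\in\X$, put $F^p_x=\iota^{-1}(\bigoplus_{n\ge p}U_n)$. Thus $F_x^p=V$ for $p\le0$, $F^1_x=\ker x$, and
\begin{equation}\label{eq:filt}
a_{(n)}b\in F_x^{p+q-n-1}\qquad\text{for }a\in F_x^p,\ b\in F_x^q .
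\end{equation}

\subsection{Rational curves}

\begin{proposition}\label{prop:curve}
There is a constant $C_1$ with the following property. For all $x,y\in\X_1$ there is a curve of ground states $\gamma$, with $\gamma_t(\omega)\le C_1$ for real $t$, such that
\begin{equation}\label{eq:order}
\sum_h(t-i)^{2h}\gamma(a_h)(t)=O((t-i)^p)\qquad\text{for all $p$ and all }a=\sum_ha_h\in F^p_x,
\end{equation}
where $a_h\in V_h$. The same holds with $(i,x)$ replaced by $(2i,y)$. In particular, for $a\in V_h$, the coefficients of $(t-i)^{-2h}$ and $(t-2i)^{-2h}$ in $\gamma(a)$ are $x(a)$ and $y(a)$.
\end{proposition}
\begin{proof}
Let $x_N,y_N\in\mathcal H_N$ represent $x|_{V_N}$ and $y|_{V_N}$ under $B$, and put
\[
\eta_\Lambda=\sum_{N,N'}\Lambda^{N+N'}\xi(x_N,y_{N'}),\qquad\Lambda\in\C .
\]
By \eqref{eq:pants} and Theorem \ref{thm:IR}(1), $\|2^{L_0}\eta_\Lambda\|\le Ce^{C_2|\Lambda|^2}$, with $C_2$ independent of $x$ and $y$. Only terms with $N=N'$ contribute to $\la\Omega,\eta_\Lambda\ra$. So this is an entire function of $\Lambda^2$, of exponential type at most $C_2$, equal to $1$ at $0$. The indicator function of such an entire function is at least $-C_2$. Hence $\|\eta_\Lambda\|\ge e^{-2C_2\Lambda^2}$ along a sequence of real $\Lambda\to+\infty$. The vectors $\xi_\Lambda=\eta_\Lambda/\|\eta_\Lambda\|$ are tame, and $\|2^{L_0}\xi_\Lambda\|\le Ce^{3C_2\Lambda^2}$. So Proposition \ref{prop:limit} applies with $E=3C_2/\log2$.

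Let $a\in F^p_x$. By \eqref{eq:filt}, $x(Y(a,w)u)=O(w^{-p})$ as $w\to\infty$, for every $u\in V$. Put $b=(-w^2)^{L_0}e^{-wL_1}\Lambda^{-L_0}a$. Invariance of $B$ gives
\[
B\Big(Y(b,w)\sum_N\Lambda^Nx_N,\,u\Big)=x\big(Y(a,\Lambda/w)\Lambda^{L_0}u\big)=O(w^p)\qquad(w\to0).
\]
The Laurent expansion of a correlation function at $t=i$ is given by the operator product with the vector inserted there, in the variable $w=i(t-i)$. Therefore
\[
\sum_{h,m}(t-i)^{2h-2m}\,\frac{(-w/\Lambda)^m}{m!}\,\Gamma_\Lambda(L_1^ma_h,t;\dots)=O((t-i)^p),
\]
whatever the other insertions are. Only the terms with $m=0$ survive as $\Lambda\to\infty$. Since the other insertions are arbitrary, \eqref{eq:order} holds for every curve in the support of $\mu$. The same argument applies at $2i$. The last claim is the case $p=1$, applied to $a-x(a)\Omega$ and $a-y(a)\Omega$.
\end{proof}

\begin{corollary}\label{cor:mult}
For every $x\in\X_1$, the map $S_{\le N}\to V/(\mathfrak a+F_x^{8N+1})$ is injective.
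\end{corollary}
\begin{proof}
Let $f=\sum_{h\le N}f_h$ lie in $\mathfrak a+F_x^{8N+1}$. Take $y\in\X_1$, and a curve $\gamma$ as above. The rational function $\sum_h(t-i)^{2h}\gamma(f_h)$ has poles only at $-i,\pm2i,\infty$, each of order at most $2N$. It vanishes to order $8N+1$ at $i$, so it is zero. Its coefficient of $(t-2i)^{-2N}$ is $(-1)^Ny(f_N)$. Hence $f_N\in\mathfrak a$. We conclude by induction on the top degree of $f$.
\end{proof}

Choose a homogeneous basis of $V$ that contains $\Omega$ and a basis of $\mathfrak a$. Let $\Bbbk\subset\C$ be the countable field generated by the structure constants of $V$ in this basis. We obtain $\Bbbk$-forms $V_\Bbbk$ and $S_\Bbbk$. We call a ground state \emph{generic} if it is injective on $S_\Bbbk$.

\begin{lemma}\label{lem:generic}
The algebra $S$ is a domain, and $\X_1$ contains a generic ground state.
\end{lemma}
\begin{proof}
Write $\|f\|=\max_{\X_1}|f|$. Let $f,g\in S_N$ with $N>0$. Choose $x$ and $y$ at which the two maxima are attained, and a curve $\gamma$ as in Proposition \ref{prop:curve}. Multiplying $\gamma(f)$ and $\gamma(g)$ by $((t^2+1)(t^2+4))^{2N}$ gives polynomials $p_1,p_2$ of degree at most $8N$, with $|p_1(i)|\ge\|f\|$ and $|p_2(2i)|\ge\|g\|$. Gelfond's inequality for products of polynomials gives
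\[
\max_{[-1,1]}|p_1p_2|\ge C^{-N}|p_1(i)|\,|p_2(2i)| .
\]
On the other hand, $|\gamma_t(fg)|\le C_1^N\|fg\|$ for real $t$, by dilation. So there is $\delta>0$, independent of $f$, $g$ and $N$, with
\begin{equation}\label{eq:gelfond}
\|fg\|\ge e^{-2N\delta}\|f\|\|g\| .
\end{equation}
Passing to powers, we see that no product of non-zero homogeneous elements vanishes. So $S$ is a domain.

If $S=\C$, the vacuum is generic. Otherwise, list the non-zero homogeneous elements of $S_\Bbbk$ of positive weight as $f_1,f_2,\dots$, and put $u_n=\log(|f_n|/\|f_n\|)/\wt f_n\le0$ on $\X_1$. Apply \eqref{eq:gelfond} to suitable products of powers, for the nested averages $\frac12u_1+\frac12(\frac12u_2+\cdots)$. This gives
\[
\max_{\X_1}\sum_{n\le m}2^{-n}u_n\ge-2\delta\qquad\text{for all }m.
\]
By compactness, there is $x\in\X_1$ with $\sum_n2^{-n}u_n(x)\ge-2\delta$. So no $f_n$ vanishes at $x$. All but countably many dilates of $x$ are then generic.
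\end{proof}

\subsection{The tangent space at a generic ground state}

Fix a generic $x\in\X_1$, and write $F^p=F^p_x$. Taking terms of lowest degree identifies $\bar V=\bigoplus_pF^p/F^{p+1}$ with a graded, $\dagger$-stable vertex subalgebra of $U$. Let $\mathfrak b_p\subset\bar V_p^*$ be the space of functionals $\la A(\cdot)\ra$, where $A$ is a derivation of $\bar V$ of degree $-p$.

\begin{lemma}\label{lem:free}
We have $\sum_{p\ge1}\dim\mathfrak b_p\le c$.
\end{lemma}
\begin{proof}
The subalgebra $\bar V$ need not be stable under $\nu_{(2)}$, so we first give it a M\"obius structure of its own. For $n\ge1$, let $Q_n$ be the orthogonal complement of $\partial\bar V_{n-1}$ in $\bar V_n$ for $(\cdot|\cdot)$, and put $Q_0=\C$. The $Q_n$ are $\dagger$-stable, and their derivatives span $\bar V$. For $a\in Q_n$ and any $b\in\bar V$, we have $\la Y(a,w)b\ra=O(w^{-2n})$ at infinity. So a correlation function of elements $b_l\in Q_{n_l}$ is regular at infinity as a density of weight $n_l$ in the $l$-th variable. Such densities, with poles of bounded order on the diagonals, form a finite-dimensional $\mathfrak{sl}_2$-module. The correlation function is invariant under translations and dilations, and hence it is M\"obius invariant.

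Let $A$ be a derivation of degree $-p$. The functional $\la A(\cdot)\ra$ kills $\partial\bar V$. So it equals $\lim_{w\to\infty}w^{2p}\la Y(a,w)\,\cdot\,\ra$ for a unique $a\in Q_p$. Writing correlation functions in the usual shorthand, we get
\[
\lim_{w\to\infty}w^{2p}\la a(w)b_1(z_1)\cdots b_m(z_m)\ra=\sum_l\la b_1(z_1)\cdots(Ab_l)(z_l)\cdots b_m(z_m)\ra .
\]
Write $Ab_l=\sum_k\partial^kc_{lk}$ with $c_{lk}\in Q_{n_l-p-k}$, and transport this identity by the map $z\mapsto1/(w-z)$. We find that $\la a(w)b_1(z_1)\cdots b_m(z_m)\ra$ equals
\[
\sum_{l,k}(w-z_l)^{-2n_l}\big((w-z_l)^2\partial_{z_l}\big)^k\Big[(w-z_l)^{2(n_l-p-k)}\la b_1(z_1)\cdots c_{lk}(z_l)\cdots b_m(z_m)\ra\Big].
\]
This is a combination of the powers $(w-z_l)^{-n}$ with $n\ge2p$, with coefficients independent of $w$. Hence $a_{(n)}b=0$ for $0\le n<2p-1$ and all $b\in\bigoplus_lQ_l$.

Identify $\mathfrak b_p$ with the space of these elements $a\in Q_p$. It is $\dagger$-stable. Let $a\in\mathfrak b_p$ and $a'\in\mathfrak b_{p'}$ with $p\ge p'$. By the last paragraph and the grading, the only $a_{(n)}a'$ with $n\ge0$ that can be non-zero is the scalar $a_{(2p-1)}a'$, when $p=p'$. This pairing is non-degenerate by positivity. So any $r$ linearly independent homogeneous Hermitian elements of $\bigoplus_p\mathfrak b_p$, of weights $p_1,\dots,p_r$, generate a Fock space in $U$ with character $\prod_{l=1}^r\prod_{n\ge p_l}(1-e^{-\beta n})^{-1}$. Its logarithm is asymptotic to $r\pi^2/6\beta$. Corollary \ref{cor:cardy} gives $r\le c$.
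\end{proof}

Let $\mathcal T_p$ be the space of tangent vectors to $\operatorname{Spec}S$ at $x$ which, as functionals on $V$, vanish on $F^{p+1}$. Note that $\mathcal T_0=0$.

\begin{proposition}\label{prop:tangent}
The space $\mathcal T=\bigcup_p\mathcal T_p$ has dimension at most $c$.
\end{proposition}
\begin{proof}
Let $x'\in\mathcal T_p$ with $p\ge1$. Since $x$ is injective on $S_\Bbbk$, the rule $x(f)\mapsto x'(f)$ is a $\Bbbk$-derivation from the subring $x(S_\Bbbk)\subset\C$ to $\C$. Extend it to a derivation $\zeta$ of the field $\C$, and let $\zeta$ act on $V=V_\Bbbk\otimes_\Bbbk\C$ through the second factor. Then $\zeta$ satisfies the Leibniz rule for all products, and
\begin{equation}\label{eq:diff}
\zeta(x(a))=x'(a)+x(\zeta a),\qquad a\in V.
\end{equation}

We claim that $\zeta F^q\subset F^{q-p}$. This is trivial for $q\le p$, and we use induction on $q$. Suppose that $a\in F^q$ and $\zeta a\in F^m\setminus F^{m+1}$, with $0\le m<q-p$. Put $b=(\zeta a)^\dagger\in F^m$. By \eqref{eq:filt}, $b_{(2m-1)}a$ lies in $F^{q-m}\subset F^{p+1}$, so it is killed by both $x$ and $x'$. Then \eqref{eq:diff} gives
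\[
x\big((\zeta b)_{(2m-1)}a\big)+x\big(b_{(2m-1)}\zeta a\big)=0 .
\]
By induction $\zeta b\in F^{m-p}$, so $(\zeta b)_{(2m-1)}a\in F^{q-p-m}\subset F^1$ and the first term vanishes. The second term is $(u|u)>0$, where $u\in U_m$ is the lowest term of $\iota(\zeta a)$. This contradiction proves the claim.

So $\zeta$ induces a derivation $A$ of $\bar V$ of degree $-p$. It is $\C$-linear because $p\ge1$. By \eqref{eq:diff}, $\la A(\cdot)\ra=-x'$ on $F^p/F^{p+1}$. Hence $\mathcal T_p/\mathcal T_{p-1}$ embeds in $\mathfrak b_p$, and Lemma \ref{lem:free} applies.
\end{proof}

\begin{theorem}\label{thm:field}
The algebra $S$ is a domain. The field $\operatorname{Frac}S_\Bbbk$ is finitely generated over $\Bbbk$, of transcendence degree at most $c$, and likewise $\operatorname{Frac}S$ over $\C$. Any two ground states lie on a rational curve in $\operatorname{Spec}S$.
\end{theorem}
\begin{proof}
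The first claim is in Lemma \ref{lem:generic}. For the last one we may assume that $x,y\in\X_1$, by dilation. In Proposition \ref{prop:curve}, the curve $a\mapsto(-(t-i)^2(t-2i)^2)^{\wt a}\gamma(a)(t)$ then passes through $x$ and $y$.

Return to the generic ground state $x$, and let $r=\dim\mathcal T\le c$. By \eqref{eq:filt}, $V/(\mathfrak a+F^p)$ is a finite-dimensional local algebra whose maximal ideal has vanishing $p$-th power. Its tangent space is contained in $\mathcal T$, so it is generated by $r$ elements of this ideal. Corollary \ref{cor:mult} gives
\begin{equation}\label{eq:growth}
\dim S_{\le N}\le\binom{8N+r}{r}.
\end{equation}
On the other hand, $\mathcal T$ provides $r$ linearly independent $\Bbbk$-derivations $\operatorname{Frac}S_\Bbbk\to\C$. So $S_\Bbbk$ contains $r$ algebraically independent elements $f_1,\dots,f_r$, say of weight at most $h$. Suppose that $g_1,\dots,g_m\in S_\Bbbk$ are linearly independent over $\Bbbk(f_1,\dots,f_r)$. Counting products of a $g_l$ with a monomial in the $f_n$ gives
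\[
\dim S_{\le N}\ge(m+o(1))\frac{N^r}{r!\,h^r}.
\]
By \eqref{eq:growth}, $m\le(8h)^r$. Hence $\operatorname{Frac}S_\Bbbk$ is a finite extension of $\Bbbk(f_1,\dots,f_r)$.
\end{proof}

For $c<1$, the algebra $R$ is finite-dimensional by Lemma \ref{lem:base}, so $S=\C$ and the theorem is trivial.

\section{The automorphism group}

\begin{theorem}\label{thm:main}
For every conformal net $\A$, the group $\Aut(\A)$ is a compact Lie group.
\end{theorem}
\begin{proof}
We use induction on $\lfloor c\rfloor$. By Lemma \ref{lem:base}, we may assume that $V$ is not $C_2$-cofinite, so that $c\ge1$. Let $x$ be a generic ground state. By Corollary \ref{cor:exist}, $\X$ contains a non-vacuum state, so $S\neq\C$ and $x$ is not the vacuum. Theorem \ref{thm:IR}(1) then forces $x(\omega)>0$. By Theorem \ref{thm:IR}(2) and the induction hypothesis, the stabilizer $G_x$ of $x$ is a compact group that embeds continuously in a Lie group. So $G_x$ is a Lie group.

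By Theorem \ref{thm:field}, there is $n$ such that the elements of $S_\Bbbk$ of weight at most $n$ generate $\operatorname{Frac}S_\Bbbk$. Let $N$ be the kernel of the action of $\Aut(\A)$ on $V_{\le n}$, and let $g\in N$. Every $f\in S_\Bbbk$ satisfies $f_1f=f_2$, for some $f_1\ne0$ and $f_2$ in the $\Bbbk$-algebra generated by those elements. The characters $x$ and $x\circ g$ of $S$ agree on $f_1$ and $f_2$, and $x(f_1)\ne0$ because $x$ is generic. Hence they agree on $f$. So $N$ is a closed subgroup of $G_x$, and is a Lie group.

The quotient $\Aut(\A)/N$ is a closed subgroup of $U(V_{\le n})$. Thus $\Aut(\A)$ is a compact extension of a Lie group by a Lie group. It has no small subgroups, and so it is a Lie group.
\end{proof}

\begin{corollary}
Let a compact group $G$ act continuously and faithfully on a conformal net $\A$, and let $G_0$ be its identity component.
\begin{enumerate}
\item The group $G$ is a Lie group. If it is totally disconnected, it is finite.
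\item Every increasing sequence of fixed-points subnets of $\A$ stabilizes.
\item The group $F=G/G_0$ is finite, and there is an equivalence of balanced $\mathrm W^*$-tensor categories
\[
\Rep(\A^G)\cong\big(\Rep^F(\A^{G_0})\big)^F .
\]
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) holds because $G$ is a closed subgroup of $\Aut(\A)$. For (2), the pointwise stabilizers of the subnets form a decreasing sequence of closed subgroups of a compact Lie group, and such a sequence stabilizes. For (3), every irreducible representation of $G$ occurs in $V$ \cite{DLM96}. So $F$ acts faithfully on $\A^{G_0}$, and the theorem of \cite{MS26} applies.
\end{proof}

\end{document}
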